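\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{de}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbf S}
\newcommand{\T}{\mathbf T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\nn}{\mathbf n}
\newcommand{\tN}{\widetilde N}
\newcommand{\tU}{\widetilde U}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dv}{div}

\title{$L^2$ cohomology of asymptotically flat manifolds}
\author{Claude}
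\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute in topological terms the space of $L^2$-harmonic forms of every complete Riemannian manifold whose curvature is bounded by a nonincreasing function $\kappa(r)$ of the distance to a point, with $\int^\infty r\kappa(r)\,dr<\infty$. This extends Carron's theorem on flat ends to the optimal rate of decay. Nothing is assumed about volume, holonomy or derivatives of the curvature. The main step is a classification: each end is bi-Lipschitz to a flat end or to an end locally isometric to the product of the Taub--NUT space with a Euclidean space. A Chern--Gauss--Bonnet formula follows.
\end{abstract}

\centerline{\bf R\'esum\'e}
\smallskip
Nous calculons la cohomologie $L^2$ r\'eduite des vari\'et\'es compl\`etes asymptotiquement plates, sous une hypoth\`ese optimale de d\'ecroissance de la courbure. La preuve repose sur une classification de leurs bouts \`a \'equivalence bilipschitzienne pr\`es.

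\bigskip
{\it Mathematics Subject Classification (2020): 58A14, 58J10, 53C20, 53C21.}

\section{Introduction}

For a complete Riemannian manifold $(M^n,g)$, let $\cH^k(M)$ be the space of square integrable $k$-forms that are closed and coclosed. On a closed manifold, Hodge theory identifies it with the real cohomology $H^k(M)$. On an open manifold it may have infinite dimension. Answering a question of Dodziuk, Carron \cite{C1} described $\cH^k(M)$ topologically when the curvature vanishes outside a compact set. We determine how fast the curvature has to decay for such a description to hold.

\begin{de}
Let $(M^n,g)$ be complete, connected and noncompact, with $n\ge2$, and let $r$ be the distance to a point $o$. We call $M$ asymptotically flat if there is a positive, continuous, nonincreasing function $\kappa$ on $[0,\infty)$ such that
\begin{equation}\label{AF}
|\Rm|\le\kappa(r),\qquad \int_0^\infty t\,\kappa(t)\,dt<\infty .
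\end{equation}
\end{de}

Here $|\Rm|$ is the operator norm of the curvature tensor. We state the result here for one end. The general case is Theorem \ref{general}.

\begin{theo}\label{main}
Let $(M^n,g)$ be asymptotically flat with one end $E$. There is an integer $\nu\in[1,n]$ such that $\vol B(o,R)$ is comparable to $R^\nu$ for large $R$.
\begin{enumerate}
\item If $\nu\le2$, then $\cH^k(M)\simeq\ima\big(H^k_c(M)\to H^k(M)\big)$.
\item If $\nu\ge3$, a finite cover of the cross-section of $E$ is a principal bundle over $\Sp^{\nu-1}$ whose fibre is a torus $\T$ of dimension $n-\nu$, and $\pi_1(E)$ acts on $H^*(\T)$ through a finite group $G\subset O(n-\nu)$. If $\iota:\T\to M$ is the immersion of a fibre, there is a long exact sequence
$$\cdots\to H^{k-1}(M)\xrightarrow{\iota^*}H^{k-1}(\T)^G\to\cH^k(M)\to H^k(M)\xrightarrow{\iota^*}H^k(\T)^G\to\cdots$$
In particular, when $G$ is trivial, $\cH^k(M)$ is isomorphic to the relative cohomology $H^k(M,\T)$ of the map $\iota$.
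\end{enumerate}
\end{theo}

The integral condition cannot be weakened. For every $\kappa$ for which the integral diverges, a construction of Abresch \cite{Ab} gives a manifold with $|\Rm|\le\kappa(r)$ and $\dim\cH^k(M)=\infty$ for all $0<k<n$ (Proposition \ref{sharp}).

Since \cite{C1}, the spaces $\cH^k(M)$ have been computed for fibred boundary metrics by Hausel, Hunsicker and Mazzeo \cite{HHM}, for certain foliated boundary metrics with compact leaves by Gell-Redman and Rochon \cite{GR}, for a class of parabolic ends by Carron \cite{C2}, and for the Chen--Teo instanton by Baird and Kunduri \cite{BK}. The first three works cover many metrics that do not satisfy \eqref{AF}. All of them, however, start from a prescribed form of the metric at infinity. In Theorem \ref{main} this form has to be deduced from the curvature bound, and this is the purpose of our second result.

\begin{theo}\label{structure}
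Let $E$ be an end of an asymptotically flat manifold and let $\varepsilon>0$. Some neighbourhood of infinity in $E$ is $(1+\varepsilon)$-bi-Lipschitz diffeomorphic either to a flat end or to an end locally isometric to $(\text{Taub--NUT})\times\R^{n-4}$.
\end{theo}

Flat ends were classified by Eschenburg and Schroeder \cite{ES}. For asymptotically flat ends, the case of Euclidean volume growth goes back to Bando, Kasue and Nakajima \cite{BKN}. Minerbe \cite{Mi} and Chen and Li \cite{CL} obtained circle and torus fibrations at infinity under additional hypotheses. The main theorem of \cite{CL} requires the holonomy of short loops to tend to the identity. This already fails for the quotient of $\R^3\times\R$ by a screw motion of irrational angle. Petrunin and Tuschmann \cite{PT} and Li and Sun \cite{LS} determined the asymptotic cones of simply connected ends, assuming only $|\Rm|=o(r^{-2})$ and a cone structure at infinity. Ricci-flat $4$-manifolds with quadratic curvature decay are studied by Li and Zhang \cite{LZ}. Theorem \ref{structure} holds in every dimension, with no condition on the holonomy, the fundamental group or the Ricci tensor.

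The $L^2$ Euler characteristic $\chi_{L^2}(M)=\sum_k(-1)^k\dim\cH^k(M)$ can now be computed, as it is in \cite{C1} for flat ends.

\begin{theo}\label{GB}
Let $(M^n,g)$ be asymptotically flat, oriented and of even dimension, and suppose that every end has volume growth of order $\nu\ge3$. Then the Euler form $\Omega^g$ is integrable and
$$\chi_{L^2}(M)=\int_M\Omega^g+\sum_Eq(E),\qquad
q(E)=\begin{cases}\dfrac1{|\pi_1(E)|}-1&\text{if }\nu=n,\\[3mm]
-\dfrac1{|G|}\displaystyle\sum_{\gamma\in G}\det(\mathrm{Id}-\gamma)&\text{if }\nu<n.\end{cases}$$
\end{theo}

The paper is organized as follows. Section 2 collects the facts on $L^2$-cohomology that we need. In Section 3 we find a sequence of scales at which the distance spheres locally resemble $\Sp^{\nu-1}\times\R^{n-\nu}$. In Section 4 we start from one such scale and follow the outgoing geodesics to infinity. This yields a flat connection, and then a family of geodesics that foliates the end, which leads to Theorem \ref{structure}. Section 5 computes the $L^2$-cohomology.

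\section{The $L^2$-cohomology}

\subsection{Definition}
Let $(M,g)$ be complete. Let $Z_2^k$ be the space of closed $L^2$ forms of degree $k$, and $B_2^k$ the $L^2$ closure of $dC_0^\infty(\Lambda^{k-1}T^*M)$. The Hodge--de Rham--Kodaira decomposition gives $\cH^k(M)\simeq Z_2^k/B_2^k$. This quotient depends only on the bi-Lipschitz class of $g$.

\subsection{Weighted primitives}
For an open set $O\subset M$, consider the Hilbert space of forms
$$\cW(O)=\Big\{\beta:\ \frac{\beta}{(2+r)\log(2+r)}\in L^2(O),\ d\beta\in L^2(O)\Big\}.$$
The following facts are standard. For the cut-off argument, see \cite[\S3.1]{C2}.

\begin{lem}\label{W}
\begin{enumerate}
\item Every element of $Z_2^k$ is congruent modulo $d\cW(M)$ to a smooth form.
\item A smooth form in $d\cW(O)$ has a smooth primitive in $\cW(O)$.
\item If $Z_2^k/d\cW^{k-1}(M)$ has finite dimension, it is isomorphic to $\cH^k(M)$.
\end{enumerate}
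\end{lem}

\begin{proof}
(1) Let $\alpha_s$ be the heat flow of $\alpha\in Z^k_2$. Then $\alpha-\alpha_1=d\int_0^1d^*\alpha_s\,ds$ and $\|d^*\alpha_s\|\le s^{-1/2}\|\alpha\|$.

(2) If $d\beta$ is smooth, the de Rham theorem for $L^2_{loc}$ forms gives $\beta=\beta_0+d\gamma$, with $\beta_0$ smooth and $\gamma\in L^2_{loc}$. A partition of unity and mollification give a smooth $\gamma'$ with $d(\gamma-\gamma')\in L^2$. Take $\beta_0+d\gamma'$.

(3) Let $\zeta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\zeta_L=\zeta(\log(2+r)/L)$. For $\beta\in\cW(M)$ we have $d(\zeta_L\beta)\to d\beta$ in $L^2$ as $L\to\infty$. Hence $dC_0^\infty\subset d\cW\subset B_2$. The range of the bounded operator $d:\cW^{k-1}\to Z_2^k$ has finite codimension, so it is closed and equals $B_2^k$.
\end{proof}

\section{The distance function at large scales}

From now on $M$ is asymptotically flat. Since $\kappa$ is nonincreasing, $t^2\kappa(t)\to0$. A \emph{ray} is a minimizing unit speed geodesic $[0,\infty)\to M$ issuing from $o$. To work \emph{at scale $R$} means to use the metric $R^{-2}g$, to divide $r$ by $R$, and to rescale the functions built from $r$ accordingly.

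\subsection{Rays}
Let $w''=\kappa w$, $w(0)=0$, $w'(0)=1$. Then $tw'-w=\int_0^ts\kappa w\,ds$, and $w(s)/s$ increases. So Hessian comparison gives, in the support sense,
\begin{equation}\label{hess}
\Hess\frac{r^2}2\le(1+\epsilon(r))\,g,\qquad \epsilon(t)=\frac1t\int_0^ts^2\kappa(s)\,ds .
\end{equation}
We have $\epsilon(t)\to0$ and $\int_0^\infty\epsilon(t)\,dt/t<\infty$. The next lemma is essentially due to Kasue \cite{Ka}.

\begin{lem}\label{rays}
The distance from $x$ to the union of the rays is $o(r(x))$.
\end{lem}

\begin{proof}
Let $x_j\to\infty$. After extraction, minimizing geodesics $\gamma_j$ from $o$ to $x_j$ converge to a ray $\gamma$. Put $\ell(t)=d(\gamma_j(t),\gamma(t))$ for $1\le t<r(x_j)$. Suppose $0<\ell(t)\le t/2$, and let $c$ be a minimizing segment from $\gamma_j(t)$ to $\gamma(t)$. On $c$ we have $t/2\le r\le2t$, hence $\epsilon(r)\le4\epsilon(2t)$. The function $r$ is smooth at both ends of $c$. By the first variation formula and \eqref{hess} along $c$, the upper right derivative of $\ell$ satisfies
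$$t\,\ell'\le t\langle\gamma',c'(\ell)\rangle-t\langle\gamma_j',c'(0)\rangle\le(1+4\epsilon(2t))\,\ell .$$
Since $\ell(1)\to0$ as $j\to\infty$, for large $j$ we obtain $\ell(t)/t\le C\ell(1)$ up to $t=r(x_j)$.
\end{proof}

\subsection{Local limits}
Let $R_j\to\infty$ and $r(x_j)/R_j\to a\in(0,\infty)$. Work at scale $R_j$, identify $T_{x_j}M$ with $\R^n$, and put $e_j=\exp_{x_j}$. We call $e_j$ a chart, although it need not be injective. On compact subsets of $B(0,a)$ the curvature tends to $0$. Hence the radially parallel frame tends uniformly to the standard frame, and its connection form tends uniformly to $0$. It follows that the pulled-back metric, its geodesics, and its parallel transport along curves of bounded length converge to the Euclidean ones.

After extraction, $r\circ e_j$ converges locally uniformly to a positive $1$-Lipschitz function $f$ on $B(0,a)$. We call $f$ a \emph{local limit} and write $F=f^2/2$. If $y_j\to y$, the base points $e_j(y_j)$ give the local limit $f(y+\cdot)$ on $B(0,a-|y|)$, up to a rotation. A property of all local limits gives a uniform asymptotic statement on $M$, by arguing by contradiction. We use this without further comment.

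\begin{lem}\label{limit}
A local limit is locally $C^{1,1}$, with $|\nabla f|=1$ and $0\le\Hess F\le1$. If rays pass through points $e_j(y_j)$ with $y_j\to y$, their tangent vectors there converge to $\nabla f(y)$.
\end{lem}

\begin{proof}
By \eqref{hess}, $F-|y|^2/2$ is concave. We show that $f$ has a local affine support from below at each point. By changing base point and scale, it suffices to do so at $0$, with $a=1$.

Lemma \ref{rays} gives rays $\gamma_j$ with $\gamma_j(1)=e_j(y_j)$ and $y_j\to0$. We may assume that $\gamma_j'(1)\to u$. Let $|v|<1/2$, and extend $v$ by parallel transport along $\gamma_j$. For fixed $L$, the curve
$$s\mapsto\exp_{\gamma_j(1+s)}\big((1-s/L)v\big),\qquad0\le s\le L,$$
ends at $\gamma_j(1+L)$. Its length tends to $|Lu-v|$, because the curvature tends to $0$ on $\{r\ge1/2\}$. Thus $f(v)\ge1+L-|Lu-v|$, and letting $L\to\infty$ gives $f(v)\ge1+\langle u,v\rangle$.

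So $f$ and $F$ are convex, which proves the first assertion. For the second, $f$ has derivative $1$ in any limit direction of rays, so that direction is $\nabla f(y)$.
\end{proof}

\subsection{A smooth exhaustion}
We smooth by convolution in the tangent spaces, as in \cite{CG}. Fix a nonzero radial function $\psi\ge0$ in $C_0^\infty(B(0,1))$, and let $0<\delta\le1/100$. At a large scale $R$, for $1/8\le r(x)\le8$, let $h_{R,\delta}(x)$ be the mean of $(r^2/2)\circ\exp_x$ for the measure $\psi(v/\delta)\,\exp_x^*d\vol$ on $T_xM$.

In a chart, with $\hat d$ the distance of the pulled-back metric, $h_{R,\delta}$ is given near $y=0$ by a quotient of two integrals in $z$ whose kernel is a smooth function of $\hat d(y,z)^2$. So it is smooth. At $y=0$, the function $\hat d(\cdot,z)^2/2$ has gradient $-z$ and, by Hessian comparison, Hessian $\mathrm{Id}+o(1)$. Let $\psi_\delta$ be the multiple of $\psi(\cdot/\delta)$ of integral $1$. Differentiating under the integral sign, we find that, for any local limit with $1/8<a<8$,
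\begin{equation}\label{jet}
\text{the value, gradient and Hessian of $h_{R_j,\delta}$ at $x_j$ tend to those of $F*\psi_\delta$ at $0$.}
\end{equation}

\begin{lem}\label{h}
Outside a compact set there is a smooth function $h$ such that, at infinity,
$$h=(1+o(1))\,r^2/2,\qquad|\nabla h|=(1+o(1))\,r,\qquad-o(1)\le\Hess h\le1+o(1).$$
For every local limit, $h\circ e_j\to F$ in $C^1_{loc}$.
\end{lem}

\begin{proof}
We have $0\le\Hess(F*\psi_\delta)\le1$ and $|F*\psi_\delta-F|\le\delta^2$. So if $\delta_i\to0$ slowly enough, \eqref{jet} shows that the functions $h_i=4^ih_{2^i,\delta_i}$ satisfy the first and third estimates on $\{2^{i-2}\le r\le2^{i+2}\}$. On overlaps, $h_i-h_{i'}$ is $o(r^2)$ and has bounded Hessian, so its gradient is $o(r)$ on slightly smaller sets.

Using cut-off functions of the $h_i/4^i$, build a partition of unity $(\zeta_i)$ supported in these smaller sets, with $|\nabla\zeta_i|\le C/r$ and $|\Hess\zeta_i|\le C/r^2$. Put $h=\sum\zeta_ih_i$. Then $\Hess h=\sum\zeta_i\Hess h_i+o(1)$, so $h$ satisfies the first and third estimates. These imply the $C^1$ convergence in charts, and the second estimate follows from $|\nabla F|=f$.
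\end{proof}

Put $\varrho=\sqrt{2h}$. The function $h$ is proper and has no critical point outside a compact set. Thus $M$ has finitely many ends, and the flow of $\nabla h$ makes each of them a product. We fix one end $E$ until the end of Section 4.

\subsection{Outgoing geodesics}

\begin{lem}\label{ode}
Let $J''=-QJ$ on $[0,T)$, where $Q$ is a matrix function with $\int_0^T(1+t)|Q|\,dt\le\eta\le1/10$. Put $\|J\|=\max(|J(0)|,|J'(0)|)$. Then
$$|J(t)|\le\tfrac{10}9(1+t)\|J\|,\qquad|J'(t)-J'(0)|\le2\eta\|J\|.$$
If $T=\infty$, the limit $J'(\infty)$ exists. If moreover $J'(\infty)=0$, then
$$|J(t)-J(0)|\le2\eta|J(0)|,\qquad|J(\infty)-J(t)|\le2|J(0)|\int_t^\infty s|Q(s)|\,ds .$$
\end{lem}

\begin{proof}
Let $b$ be the supremum of $|J|/(1+t)$ on a compact interval $[0,T']$. On this interval $|J'(t)-J'(0)|\le\eta b$, so $b\le\|J\|+\eta b$. This proves the first assertions.

If $J'(\infty)=0$, then $J(t)-J(0)=\int_0^\infty\min(s,t)\,Q(s)J(s)\,ds$. The number $b_L=\sup_t|J(t)|/\max(1,t/L)$ is finite, and
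$$\min(s,t)\max(1,s/L)\le s\max(1,t/L).$$
Hence $b_L\le|J(0)|+\eta b_L$. Letting $L\to\infty$ gives $|J|\le2|J(0)|$, and the integral equation gives the two remaining bounds.
\end{proof}

Put $q_R(t)=R^2\kappa(R(1+t)/2)$. Then $(1+t)^2q_R(t)\to0$ as $t\to\infty$, and
$$\int_0^\infty(1+t)\,q_R(t)\,dt=4\int_{R/2}^\infty s\kappa(s)\,ds\longrightarrow0\qquad(R\to\infty).$$

\begin{lem}\label{escape}
At any sufficiently large scale $R$, let $|r(x)-1|\le1/100$, and let $v\in T_xM$ be a unit vector with $|v-\nabla h|\le1/4$. Then $r(\exp_xtv)\ge(1+t)/2$ for all $t\ge0$. In particular $|\Rm|\le q_R(t)$ along this geodesic.
\end{lem}

\begin{proof}
By Lemmas \ref{rays}, \ref{limit} and \ref{h}, there are a ray $\gamma$ and a path of unit vectors $v_s$, $0\le s\le1$, from $\gamma'(1)$ to $v$, whose horizontal and vertical speeds are at most $1/3$. As long as the asserted inequality holds for all the geodesics $\exp tv_s$, Lemma \ref{ode} bounds the Jacobi fields of this family by $\frac{10}{27}(1+t)$. Since $r(\gamma(1+t))=1+t$, this gives the stronger inequality $r(\exp tv_s)\ge\frac{17}{27}(1+t)$. We conclude by continuity.
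\end{proof}

\begin{lem}\label{volume}
Let $A_R=E\cap\{e^{-4}R\le\varrho\le e^4R\}$. For every $\eta>0$ there is $c>0$ such that $\vol B(x,\eta R)\ge c\vol A_R$ for all large $R$ and all $x\in A_R$.
\end{lem}

\begin{proof}
Let $\Sigma_R=E\cap\{\varrho=R\}$, which is connected, and fix a large $R_0$. For large $R$, Lemmas \ref{ode} and \ref{escape} show that the map $x\mapsto\exp_x(R\,\nabla h/|\nabla h|)$ on $\Sigma_{R_0}$ has differential $O(R)$ and takes values in $\{R/3\le\varrho\le3R\}$. On this set, the projection to $\Sigma_R$ along the flow of $\nabla h$ has bounded differential, since the flow time and $\Hess h$ are bounded.

The composite $\Sigma_{R_0}\to\Sigma_R$ is homotopic, along the geodesics, to the diffeomorphism given by the flow. Its degree modulo $2$ is therefore $1$, and it is onto. Hence $\Sigma_R$ and $A_R$ have intrinsic diameter $O(R)$.

We may assume that $\eta$ is small. By the Bishop--Gromov inequality, neighbouring balls of radius $\eta R$ have comparable volumes, and each point of a maximal $\eta R$-separated subset of $A_R$ has a bounded number of neighbours. By the diameter bound, this subset has bounded cardinality and all these balls have comparable volumes.
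\end{proof}

\subsection{Good scales}
The next statement is close to the Key Lemma of \cite{PT}, which is proved there by collapsing theory. We use instead the fact that the logarithm of the volume is almost convex in $\log r$.

\begin{pro}\label{good}
There are an integer $\nu\in[1,n]$ and scales $R_j\to\infty$ with the following property. Every local limit at these scales, with base points in $E$ and $a\in[1/4,4]$, coincides on $B(0,1/10)$ with the distance to an affine subspace of codimension $\nu$.
\end{pro}

\begin{proof}
Write $\Delta=\dv\nabla$, $H=\Delta h$ and $s=\log\varrho$. Then $H$ is bounded and $\langle\nabla h,\nabla s\rangle=1+o(1)$. Choose a smooth $\varphi\ge0$, supported in $[-4,4]$ and equal to $1$ on $[-3,3]$. Put $\varphi_\tau=\varphi(s-\tau)$ and $\cV(\tau)=\int_E\varphi_\tau$. By Lemma \ref{volume}, the support of $\varphi_\tau$ has volume $O(\cV)$. Integrating by parts, and writing $\approx$ for equality up to $o(\cV)$ as $\tau\to\infty$, we get
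$$\cV'\approx\int H\varphi_\tau,\qquad\cV''=\int\varphi''(s-\tau)\approx-\int H\varphi'(s-\tau)\approx\int\varphi_\tau\dv(H\nabla h).$$
Bochner's formula reads
$$\dv(H\nabla h)=H^2+\tfrac12\Delta|\nabla h|^2-|\Hess h|^2-\Ric(\nabla h,\nabla h).$$
The last term tends to $0$. Since $h\Delta\varphi_\tau$ is bounded,
$$\int\tfrac12\varphi_\tau\Delta|\nabla h|^2=\int\tfrac12|\nabla h|^2\Delta\varphi_\tau\approx\int h\Delta\varphi_\tau=\int H\varphi_\tau .$$
By Lemma \ref{h}, $H-|\Hess h|^2\ge-o(1)$. Hence $\cV''\ge\int H^2\varphi_\tau-o(\cV)$, that is,
$$(\log\cV)''\ge\operatorname{Var}_\tau(H)-o(1),$$
where the variance is taken for the probability measure $\varphi_\tau\,d\vol/\cV$. As $(\log\cV)'$ is bounded, there are $\tau_j\to\infty$ along which the variance tends to $0$ and the mean of $H$ tends to a real number $\nu$. Put $R_j=e^{\tau_j}$.

At scale $R_j$, let $b_j(x)$ be the Lebesgue mean of $|H-\nu|\circ\exp_x$ over $B(0,1/10)$. The geodesic flow preserves the Liouville measure, so
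$$\int_{E\cap\{1/5\le\varrho\le5\}}b_j\le\int_{E\cap\{e^{-3}\le\varrho\le e^3\}}|H-\nu|=o(\vol A_{R_j}).$$
By Lemma \ref{volume}, base points as in the statement can be moved by $o(1)$ so that $b_j(x_j)\to0$. This does not change the local limit. Since $h\circ e_j\to F$ in $C^1$, we obtain $\Delta F=\nu$ weakly on $B(0,1/10)$. In particular $F$ is smooth there.

Put $P=\Hess F$. Differentiating $|\nabla F|^2=2F$ gives $P\nabla F=\nabla F$, and taking its Laplacian gives $|P|^2=\nu$. The entries of $P$ are harmonic and the sum of their squares is constant, so $P$ is constant. Since $0\le P\le1$ and $\operatorname{tr}P^2=\operatorname{tr}P$, it is an orthogonal projection, of rank $\nu$. Finally $F(y)=|Py+\nabla F(0)|^2/2$, where $0\ne\nabla F(0)\in\ima P$.
\end{proof}

For these limits, $F*\psi_{1/100}=F+c$ on $B(0,1/20)$, with $c$ depending only on $\nu$ and $\psi$. Put
$$k_j=h_{R_j,1/100}-c,\qquad P_j=\Hess k_j .$$
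Apply \eqref{jet} at all base points $e_j(y_j)$. It shows that $k_j$, $\nabla k_j$ and $P_j$ converge to $F$, $\nabla F$ and $P$, uniformly on $B(0,1/20)$. Cutting paths into short pieces, we deduce the following, uniformly on $E\cap\{1/4\le r\le4\}$ at scale $R_j$.

\begin{itemize}
\item[$(\star)$] We have $k_j=h+o(1)$ and $\nabla k_j=\nabla h+o(1)$. The tensor $P_j$ is within $o(1)$ of an orthogonal projection of rank $\nu$, and it fixes $\nabla k_j$ and the tangent vectors of rays up to $o(1)$. For every fixed $L$, it is parallel up to $o(1)$ along paths of length at most $L$.
\end{itemize}

\section{Geometry of asymptotically flat ends}

\subsection{The models}
Put $m=n-\nu$, and let $\mu$ be the round volume form of $\Sp^{\nu-1}$ with total mass $1$.

\begin{de}\label{model}
Let $N^{n-1}$ be closed and connected, with universal cover $\tN$, and let $\Gamma=\pi_1(N)$ be represented in $O(\nu)\times O(m)$. Let $\sigma:\tN\to\Sp^{\nu-1}$ be a smooth equivariant submersion, and $\omega$ a smooth equivariant $\R^m$-valued $1$-form that is an isomorphism on $\ker d\sigma$ at each point. Suppose that either
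\begin{enumerate}
\item $d\omega=0$, in which case we put $\lambda=0$; or
\item $\nu=3$ and $d\omega=\lambda\,\sigma^*\mu$ for a constant vector $\lambda\ne0$.
\end{enumerate}
The associated model end is $(t_0,\infty)\times N$ with the metric $g_0=dt^2+t^2|d\sigma|^2+|\omega|^2$.
\end{de}

In the first case $\omega=dy$, and $(t\sigma,y)$ is a local isometry to $\R^n$, so $g_0$ is flat. In the second case write $\omega=\lambda\omega_1+dy$, with $y$ taking values in $\lambda^\perp$. As $t\to\infty$, $g_0$ is asymptotic to
$$\phi\,(dt^2+t^2|d\sigma|^2)+\phi^{-1}|\lambda|^2\omega_1^2+|dy|^2,\qquad\phi=1+\frac{|\lambda|}{4\pi t},$$
which is the Gibbons--Hawking form of $(\text{Taub--NUT})\times\R^{n-4}$. So Theorem \ref{structure} follows from the next statement.

\begin{theo}\label{models}
For every $\varepsilon>0$ there is a diffeomorphism from a model end onto a neighbourhood of infinity in $E$ under which $(1-\varepsilon)g_0\le g\le(1+\varepsilon)g_0$.
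\end{theo}

The proof occupies the rest of this section. We work at a good scale $R_j$ with $j$ large, and write $q=q_{R_j}$. The symbol $o(1)$ refers to $j\to\infty$ and is uniform in all other variables. Limits as $t\to\infty$ are taken with $j$ fixed.

Let $N=E\cap\{k_j=1/2\}$, with outward unit normal $\nn$. By $(\star)$, $N$ is a graph over $E\cap\{\varrho=1\}$ along the flow of $\nabla h$. So it is connected and bounds a neighbourhood of infinity $E_j$. Moreover
\begin{equation}\label{shape}
\nn=\nabla h+o(1),\qquad\nabla_w\nn=P_jw+o(1)|w|\quad(w\in TN).
\end{equation}

\subsection{The connection at infinity}
Almost parallel frames on ends of this kind were already used by Greene, Petersen and Zhu \cite{GPZ}. We construct an exactly flat connection on the space of outgoing geodesics.

Let $p:U\to N$ be the bundle of unit vectors $v\in TM|_N$ with $|v-\nn|<1/5$. Its fibres are discs, and Lemma \ref{escape} applies to all its elements. Put $G_t(v)=\exp tv$. Parallel transport along the geodesics identifies $G_t^*TM$ with $p^*TM$. Let $\nabla^t$ be the connection on $p^*TM$ obtained by pulling back the Levi-Civita connection by $G_t$.

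For $w\in TU$, let $J_w(t)=dG_t(w)$ be the corresponding Jacobi field, and put $|w|=\|J_w\|$. Up to sign, $\partial_t\nabla^t_w$ is the endomorphism $\Rm(\partial_tG_t,J_w)$. So Lemma \ref{ode} gives
\begin{equation}\label{dt}
|\partial_t\nabla^t_w|\le q(t)|J_w(t)|\le2(1+t)q(t)|w| .
\end{equation}
Hence $\nabla^t$ converges uniformly to a continuous metric connection $\nabla^\infty=\nabla^0+o(1)$. The curvature of $\nabla^t$ is bounded by $4(1+t)^2q(t)$, which tends to $0$. So $\nabla^\infty$ has trivial holonomy around contractible loops.

On the universal cover $\tU$ we thus have a $\nabla^\infty$-parallel orthonormal frame. It is of class $C^1$ because the connection is continuous. It defines a representation of $\Gamma=\pi_1(N)$ in $O(n)$. Vectors are henceforth written in this frame. Along paths of bounded length, the frame is parallel up to $o(1)$ for the Levi-Civita connection.

The tautological section $v\mapsto v$ has $\nabla^t_w$-derivative $J_w'(t)$. It therefore becomes an equivariant $C^1$ map
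$$u:\tU\to\Sp^{n-1},\qquad du(w)=J_w'(\infty).$$
One should think of $u(v)$ as the direction at infinity of the geodesic $\exp tv$.

Define the equivariant $\R^n$-valued $1$-form $\theta_t$ on $\tU$ by $\theta_t(w)=J_w(t)$. The Levi-Civita connection has no torsion, so $d\theta_t=(\nabla^\infty-\nabla^t)\wedge\theta_t$. If $du(w)=0$, then $|J_w|\le2|w|$ by Lemma \ref{ode}. With \eqref{dt}, this gives
\begin{equation}\label{dtheta}
|d\theta_0|=o(1),\qquad|d\theta_t(w,w')|\le8|w||w'|\int_t^\infty(1+s)q(s)\,ds\quad\text{if }du(w)=0.
\end{equation}

\subsection{The map to the sphere}
When a ray meets $N$, its tangent vector is $\nn+o(1)$ and so belongs to $U$. Let $V\subset\R^n$ be the span of the $u(v)$, where $v\in\tU$ runs over all lifts of such tangent vectors. This subspace is $\Gamma$-invariant. Let $\Pi$ be the orthogonal projection onto it.

\begin{lem}\label{V}
We have $\dim V=\nu$. For every $x\in\tN$, in the frame at $\nn(x)$, we have $\Pi=P_j(x)+o(1)$.
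\end{lem}

\begin{proof}
Let $v_0,\dots,v_\nu\in\tU$ be lifts of tangent vectors of rays, and join them by a smooth path $c$. For $i>j$ put $t=R_i/R_j$. By Lemmas \ref{ode} and \ref{escape}, at scale $R_i$ the path $G_t\circ c$ lies in $E\cap\{1/4\le r\le4\}$, and its length is bounded independently of $i$. Transport the tangent vectors of the $\nu+1$ rays along this path to a common point. By $(\star)$, their distance to some $\nu$-plane tends to $0$ as $i\to\infty$. This transport is that of $\nabla^t$ along $c$, which tends to that of $\nabla^\infty$. Thus $u(v_0),\dots,u(v_\nu)$ are linearly dependent, and $\dim V\le\nu$.

Now let $j\to\infty$ and take a local limit at any points $x_j\in\tN$. Near $0$, the hypersurface $N$ converges to a piece of the cylinder $\{f=1\}$, whose normals span $\ima P$. By Lemmas \ref{rays} and \ref{limit}, each of these normals is a limit of tangent vectors of rays at points of $N$. Since the frame is parallel up to $o(1)$, every limit of $V$ contains $\ima P$. Together with $\dim V\le\nu$, this proves both assertions.
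\end{proof}

Identify $V$ with $\R^\nu$ and $V^\perp$ with $\R^m$. By \eqref{shape} and Lemmas \ref{ode} and \ref{V}, the map $u\circ\nn$ takes values within $o(1)$ of $V$ and has differential $\Pi+o(1)$. Project it to $V$, approximate the result in $C^1$ by a smooth section of the flat bundle $\tN\times_\Gamma V$, and normalize. We obtain a smooth equivariant map
$$\sigma:\tN\to\Sp^{\nu-1},\qquad\sigma=u\circ\nn+o(1),\qquad d\sigma=\Pi|_{TN}+o(1).$$
Since $\Pi\nn=\nn+o(1)$, the map $d\sigma$ has $\nu-1$ singular values close to $1$. So $\sigma$ is a submersion, and $\cF=\ker d\sigma$ is within $o(1)$ of $V^\perp$.

On each fibre of $\tU\to\tN$, the map $u$ is $C^1$-close to the inclusion of a spherical cap, by Lemma \ref{ode}. So for each $x$ there is a unique vector $\xi(x)$ in the fibre such that
$$u(\xi(x))=\sigma(x).$$
The section $\xi$ is $C^1$ by the implicit function theorem. It descends to $N$, and $\xi=\nn+o(1)$. Define $\Phi(t,x)=\exp_x(t\,\xi(x))$.

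\begin{lem}\label{Phi}
The map $\Phi$ is a $C^1$ diffeomorphism from $[0,\infty)\times N$ onto $E_j$. For $w=w_1+w_2\in\cF^\perp\oplus\cF=TN$ and $b\in\R$,
$$|d\Phi(b\,\partial_t+w)|^2=(1+o(1))\big(b^2+(1+t)^2|w_1|^2+|w_2|^2\big).$$
\end{lem}

\begin{proof}
The Jacobi field $J(t)=d\Phi(w)$ satisfies $J(0)=w$ and $J'(\infty)=d\sigma(w)$. We apply Lemma \ref{ode}. If $w\in\cF$, then $J(t)=w+o(1)|w|$. If $w\in\cF^\perp$, then $J'(0)=w+o(1)|w|$, and so $J(t)=(1+t)(w+o(1)|w|)$. Finally $d\Phi(\partial_t)$ is the parallel transport of $\xi=\nn+o(1)$. This proves the estimate, and $\Phi$ is a local diffeomorphism.

Along each of these geodesics, $k_j$ has initial derivative $1+o(1)$, and second derivative at least $-o(1)$ for $t\le2$. For $t\ge2$ we have $r\ge3/2$. So the geodesic enters $E_j$ and never returns to $N$. By Lemma \ref{escape}, $\Phi$ is proper. It is therefore a covering of $E_j$, and it has one sheet because each point of $N$ has one preimage.
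\end{proof}

\subsection{The form $\omega$}
Put $\vartheta_t=(1-\Pi)\,\xi^*\theta_t$. This is a continuous equivariant $\R^m$-valued $1$-form on $\tN$ with continuous differential. The form $\vartheta_0$ is $C^1$. By \eqref{dtheta} and Lemma \ref{ode}:
\begin{itemize}
\item[(a)] $\vartheta_0=(1-\Pi)|_{TN}+o(1)$ and $d\vartheta_0=o(1)$;
\item[(b)] as $t\to\infty$, $\vartheta_t|_\cF$ converges uniformly to a limit $B=\vartheta_0|_\cF+o(1)$;
\item[(c)] as $t\to\infty$, $d\vartheta_t(w,\cdot)\to0$ uniformly for unit vectors $w\in\cF$.
\end{itemize}

\begin{lem}\label{omega}
There is a form $\omega$ as in Definition \ref{model} with $\omega|_\cF=\vartheta_0|_\cF+o(1)$.
\end{lem}

\begin{proof}
Equivariant forms are forms on $N$ with values in a flat Euclidean bundle, so Hodge theory applies to them. It suffices to find a continuous $\omega$. Indeed, a continuous $1$-form with smooth differential is the sum of a smooth form and the differential of a $C^1$ section, and this section can be approximated in $C^1$ by smooth ones.

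\emph{The case $\nu\le2$.} Here $\cF$ has codimension at most $1$, so (c) says that $d\vartheta_t\to0$ uniformly. Let $\mathcal G$ be the Green operator of $N$. The operator $d^*\mathcal G$ has order $-1$, so it is bounded on continuous forms. For large $t$, the closed form $\omega=\vartheta_t-d^*\mathcal G\,d\vartheta_t$ is as required.

\emph{The case $\nu\ge3$.} We average $B$ over the sphere. Choose a smooth equivariant form $\vartheta$ that is $C^1$-close to $\vartheta_0$, so that it also satisfies (a). Its kernel is a complement of $\cF$ on which $d\sigma$ is almost isometric. We call it horizontal. Let
$$D=\{(x,v):x\in\tN,\ v\in T_{\sigma(x)}\Sp^{\nu-1},\ |v|\le\pi\},$$
and let $\Psi(x,v)$ be the endpoint of the horizontal lift from $x$ of the geodesic $\exp sv$, $0\le s\le1$. Define, by integration along the fibres of $D\to\tN$,
$$\omega=\lim_{t\to\infty}\int_{D/\tN}\Psi^*(\vartheta_t\wedge\sigma^*\mu).$$
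The form $\vartheta_t\wedge\sigma^*\mu$ depends only on $\vartheta_t|_\cF$, so the limit exists and is uniform, by (b). It is equivariant, since an element of $\Gamma$ that changes the sign of $\mu$ also reverses the orientation of the fibres.

Let $w\in\cF_x$. The point $\sigma(x)$ does not move in the direction $w$, so we may differentiate $\Psi(x,sv)$ in this direction with $v$ fixed. The derivative $w_s$ lies in $\cF$, and
$$\omega(w)=\int_{|v|\le\pi}B(w_1)\,\exp_{\sigma(x)}^*\mu ,$$
where $\exp_{\sigma(x)}^*\mu$ is a probability measure. Since the lifts are horizontal,
$$\Big|\frac d{ds}\vartheta(w_s)\Big|=|d\vartheta(\partial_s\Psi,w_s)|\le o(1)\,|\vartheta(w_s)| .$$
Hence $B(w_1)=\vartheta_0(w)+o(1)|w|$ for every $v$, and $\omega|_\cF=\vartheta_0|_\cF+o(1)$.

It remains to compute $d\omega$. By (c), $d(\vartheta_t\wedge\sigma^*\mu)=d\vartheta_t\wedge\sigma^*\mu\to0$ uniformly. On $\partial D$ we have $\sigma(\Psi(x,v))=-\sigma(x)$. Stokes' formula for integration along the fibres therefore gives
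$$d\omega=\pm\lim_{t\to\infty}\Big(\int_{\partial D/\tN}\Psi^*\vartheta_t\Big)\wedge\sigma^*\mu .$$
The fibres of $\partial D$ have dimension $\nu-2$. If $\nu\ge4$, the integral of a $1$-form along them vanishes, and $d\omega=0$.

If $\nu=3$, the integral is a function $\lambda_t(x)$, namely the period of $\vartheta_t$ on a loop in $\sigma^{-1}(-\sigma(x))$. This loop is tangent to $\cF$. So $\lambda_t$ converges uniformly by (b), and $d\lambda_t=\pm\int_{\partial D/\tN}\Psi^*d\vartheta_t$ tends to $0$ by (c). The limit is therefore constant, and $d\omega=\lambda\,\sigma^*\mu$ for a constant $\lambda$, possibly zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{models}]
For $w=w_1+w_2\in\cF^\perp\oplus\cF$, we have
$$|d\sigma(w)|=(1+o(1))|w_1|,\qquad|\omega(w_2)|=(1+o(1))|w_2|,\qquad|\omega(w_1)|\le C_j|w_1| .$$
Choose $j$ large, and then $t$ large compared with $C_j$. By Lemma \ref{Phi}, the ratio of $\Phi^*g$ to $dt^2+(1+t)^2|d\sigma|^2+|\omega|^2$ is as close to $1$ as we wish. To return to the original scale, take $R_j(1+t)$ as radial variable and replace $\omega$ by $R_j\omega$. Finally, approximate $\Phi$ by a smooth diffeomorphism in the strong $C^1$ topology.
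\end{proof}

\section{Topology and $L^2$-harmonic forms}

By Theorem \ref{models}, a bi-Lipschitz change of metric makes each end a model end. In \S\S5.1--5.4 we assume that this has been done. A translation of $t$ is also a bi-Lipschitz change, so we may assume that $g=g_0$ for $t>1/2$. For each end we write
$$O=(1,\infty)\times N,\qquad E=[2,\infty)\times N .$$
At infinity $t$ is comparable to $r$, and the volume density is $t^{\nu-1}$. So the end has volume growth of order $\nu$. We call it \emph{parabolic} if $\nu\le2$ and \emph{non-parabolic} otherwise.

\subsection{The cross-section of a non-parabolic end}
Let $\nu\ge3$, and give $\tN$ the complete metric $|d\sigma|^2+|\omega|^2$. For $z\in\R^m$, define the vector field $X_z$ by $d\sigma(X_z)=0$ and $\omega(X_z)=z$. These fields are complete, commute, and preserve $\sigma$ and $\omega$.

Write $\R^l=\lambda^\perp\subset\R^m$, and let $dy$ be the $\R^l$-component of $\omega$. The flows of the $X_z$ with $z\in\R^l$ split $\tN$ isometrically as $Y\times\R^l$, where $Y=y^{-1}(0)$ is complete and simply connected. If $\lambda=0$, then $\sigma:Y\to\Sp^{\nu-1}$ is a local isometry, hence an isometry. If $\lambda\ne0$, then $\sigma:Y\to\Sp^2$ is a Riemannian submersion whose fibres are the orbits of $X_\lambda$. Horizontal transport commutes with the flow of $X_\lambda$, so $Y$ is a principal bundle with connection $\omega_1$ and curvature $\mu$. As $\int\mu\ne0$ and $Y$ is simply connected, it is the Hopf bundle.

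Let $K$ be the compact group of isometries of $Y$ that cover an isometry of the sphere. Then $\Gamma$ is a discrete cocompact subgroup of $K\times\Isom(\R^l)$, which is a closed subgroup of a Euclidean group. We use Bieberbach's theorems \cite[\S3.2]{Wo}: a discrete group of Euclidean isometries is virtually free abelian, and a cocompact one is virtually a lattice of translations. Recall also that the closure of an abelian subgroup of $K$ has a torus of finite index.

It follows that $\Gamma$ has a normal subgroup $\Gamma'$ of finite index which acts faithfully on $\R^l$ as a lattice of translations, and on $Y$ through a torus $K_0\subset K$. If $\lambda\ne0$, we enlarge $K_0$ so that it contains the Hopf circle, which is central in the identity component of $K$. The group $\Gamma'$ acts trivially on $\R^m$, so the image $G$ of $\Gamma$ in $O(m)$ is finite. Put $N'=\tN/\Gamma'$.

Extend $\Gamma'\to K_0$ to a homomorphism $\chi:\R^l\to K_0$. The formula $z\cdot(x,y)=(\chi(z)x,y+z)$ defines an action of $\R^l/\Gamma'$ on $N'$. Together with the Hopf circle if $\lambda\ne0$, it gives a free action of a torus $\T$ with Lie algebra $\R^m$, and $N'/\T=\Sp^{\nu-1}$. Let $\iota:\T\to N$ be the projection of an orbit. We put
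$$A=(\Lambda^*(\R^m)^*)^G=H^*(\T)^G,$$
and regard $A$ as a complex with zero differential. Define $I:\Omega^*(N)\to A$ by
$$I(\alpha)(z_1,\dots,z_k)=\frac1{\vol N'}\int_{N'}\alpha(X_{z_1},\dots,X_{z_k})\,d\vol .$$
Since the $X_z$ commute and preserve the volume, $I\circ d=0$.

For $a\in\Lambda^*(\R^m)^*$, write $a(\omega)$ for the pull-back of $a$ by $\omega$. Let $C$ be the space of $\Gamma$-invariant forms of the type $\sigma^*\mu\wedge a(\omega)$. They are closed and lie in $\ker I$. Their pull-backs to $O$ are $O(t^{1-\nu})$, hence square integrable.

\begin{lem}\label{link}
The map $I$ is onto and induces $\iota^*$ in cohomology. The inclusion $C\subset\ker I$ induces an isomorphism $C\simeq H^*(\ker I)$.
\end{lem}

\begin{proof}
For $a\in A$ we have $I(a(\omega))=a$, so $I$ is onto. We claim that the subcomplex $A(\omega)\oplus C$ computes $H^*(N)$. The torus $\mathbb K=(K_0\times\R^l)/\Gamma'$ acts on $N'$, so $H^*(N')$ is computed by the $\mathbb K$-invariant forms. These make up the complex $\Omega^*(\Sp^{\nu-1})^{K_0}\otimes\Lambda^*(\R^m)^*$, with differential determined by $d\omega=\lambda\mu$. Replacing the first factor by the span of $1$ and $\mu$ does not change the cohomology. This is clear if $\lambda=0$. If $\lambda\ne0$, it follows from the five lemma, applied to the subcomplex of forms not involving $\omega_1$ and to the quotient by it. Taking $\Gamma/\Gamma'$-invariants proves the claim.

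Now compare the exact sequences $0\to C\to A(\omega)\oplus C\to A\to0$ and $0\to\ker I\to\Omega^*(N)\to A\to0$. The five lemma gives $C\simeq H^*(\ker I)$.

Finally, every class in $H^*(N)$ has a representative $a(\omega)+c$ with $c\in C$ and $a(\omega)$ closed. Then $a(\omega)$ involves only $dy$, so $\iota^*a(\omega)=a$. An orbit of $\T$ lifts to a set that $\sigma$ maps into an orbit of a torus in $SO(\nu)$. The latter has dimension at most $\nu/2<\nu-1$, so $\iota^*c=0$.
\end{proof}

\subsection{The parabolic ends}
Write $\|\cdot\|_t$ for the $L^2$ norm on $\{t\}\times N$. The next proof is the argument of \cite[\S3.3]{C2}.

\begin{lem}\label{par}
If $\nu\le2$, every smooth closed $L^2$ form on $M$ restricts to an element of $d\cW(O)$. Moreover, every smooth closed form pulled back from $N$ lies in $\cW(O)$.
\end{lem}

\begin{proof}
For a form $\gamma$ on $N$ and $1\le s\le t$, the expression of $g_0$ gives
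$$t^{-1}\|\gamma\|_1^2\le\|\gamma\|_t^2\le(t/s)\|\gamma\|_s^2 .$$
The upper bound proves the second assertion. Let $\alpha=\alpha_t+dt\wedge\gamma_t$ be closed and $L^2$. By the lower bound, $\liminf\|\alpha_t\|_1=0$. The cohomology class of $\alpha_t$ does not depend on $t$, so it vanishes, and $\alpha_1=d\beta_1$. Then $\beta_t=\beta_1+\int_1^t\gamma_s\,ds$ defines a primitive of $\alpha$, and
$$\|\beta_t\|_t\le t^{1/2}\Big(\|\beta_1\|_1+\int_1^ts^{-1/2}\|\gamma_s\|_s\,ds\Big).$$
Hardy's inequality in the variable $\log t$ gives
$$\int_1^\infty\frac{\|\beta_t\|_t^2}{t^2(1+\log t)^2}\,dt\le2\|\beta_1\|_1^2+8\int_1^\infty\|\gamma_s\|_s^2\,ds<\infty .\qedhere$$
\end{proof}

\subsection{The non-parabolic ends}

\begin{lem}\label{nonpar}
If $\nu\ge3$, every closed $L^2$ form $\alpha$ on $O$ lies in $C+d\cW(O)$.
\end{lem}

\begin{proof}
All the primitives $\beta$ below satisfy $\beta/t\in L^2$.

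Suppose first that $O$ is the exterior $Z$ of the unit ball in $\R^\nu$. In degree $0$, $\alpha$ vanishes. In positive degree, we may subtract a multiple of $\mu$ so that $\alpha$ is exact. It then has an $L^2$ primitive on $\{1<t<2\}$. After subtracting the differential of a cut-off of this primitive, $\alpha$ extends by zero to a closed $L^2$ form on $\R^\nu$. The Fourier transform gives a primitive $\beta$ in the homogeneous Sobolev space $\dot H^1(\R^\nu)$, and $\beta/t\in L^2$ by Hardy's inequality. If $\alpha$ is $K_0$-invariant, averaging makes the primitive $K_0$-invariant.

In general we work on $(1,\infty)\times N'$, and average over $\Gamma/\Gamma'$ at the end. The torus $\mathbb K$ acts by isometries, with Killing fields of length $O(t)$. We use Hitchin's argument \cite{Hi}. For $X$ in the Lie algebra of $\mathbb K$,
$$(\exp X)^*\alpha-\alpha=d\int_0^1(\exp sX)^*\,\mathrm{int}_X\alpha\;ds .$$
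Integrating over a bounded fundamental domain for $\mathbb K$, we may assume that $\alpha$ is $\mathbb K$-invariant. Expand it in the monomials in $dy$. Each coefficient is closed and $L^2$. If $\lambda=0$, the coefficients are $K_0$-invariant forms on $Z$, and the first case applies.

If $\lambda\ne0$, a coefficient has the form $a+\omega_1\wedge b$, where $a$ and $b$ are $K_0$-invariant $L^2$ forms on $Z$ and $db=0$. Write $b=c\mu+d\beta$ with $c\in\R$. Then
$$a+\omega_1\wedge b+d(\omega_1\wedge\beta)=(a+\mu\wedge\beta)+c\,\omega_1\wedge\mu .$$
The form $a+\mu\wedge\beta$ is closed, and it is $L^2$ because $|\mu|=O(t^{-2})$. The first case applies to it as well.
\end{proof}

\subsection{The main result}
Let $M_0$ be the compact manifold with boundary obtained by removing the interiors of the ends $E$. Let $\Omega(M_0,\ker I)$ be the complex of smooth forms on $M_0$ whose pull-back to the cross-section of each non-parabolic end lies in $\ker I$. Let $\Omega_0(M_0,\ker I)$ be the subcomplex of those forms that also pull back to zero on the cross-sections of the parabolic ends.

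\begin{theo}\label{general}
For every asymptotically flat manifold,
$$\cH^k(M)\simeq\ima\Big(H^k\big(\Omega_0(M_0,\ker I)\big)\longrightarrow H^k\big(\Omega(M_0,\ker I)\big)\Big).$$
\end{theo}

A map between complexes of vector spaces is determined up to homotopy by its effect on cohomology. So by Lemma \ref{link}, the right-hand side depends only on $M_0$, on which ends are parabolic, and on the maps $\iota^*:H^*(N)\to H^*(\T)^G$ of the other ends.

\begin{proof}
Let $\cC$ be the complex of smooth forms on $M$ that agree on each non-parabolic end $E$ with the pull-back of an element of $C$. Let $\cC_0\subset\cC$ consist of those that vanish on the parabolic ends. The forms vanishing on all the ends compute $H^*(M_0,\partial M_0)$. Hence, by Lemma \ref{link} and the five lemma, the restriction maps $\cC\to\Omega(M_0,\ker I)$ and $\cC_0\to\Omega_0(M_0,\ker I)$ induce isomorphisms in cohomology. These cohomology spaces have finite dimension.

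The elements of $\cC_0$ are square integrable, so there is a natural map
$$H^k(\cC_0)\longrightarrow Z_2^k/d\cW^{k-1}(M).$$
By Lemma \ref{W}(3), it suffices to show that this map is onto and has the same kernel as $H^k(\cC_0)\to H^k(\cC)$.

\emph{Surjectivity.} By Lemma \ref{W}(1), a class has a smooth representative $\alpha$. By Lemmas \ref{par}, \ref{nonpar} and \ref{W}(2), on each $O$ we have $\alpha=c+d\beta$, with $\beta\in\cW(O)$ smooth, and with $c\in C$ on a non-parabolic end and $c=0$ on a parabolic one. Cut the forms $\beta$ off in $\{1<t<2\}$ and extend them by zero. Then $\alpha-d\beta\in\cC_0$.

\emph{The kernel.} Let $\alpha\in\cC_0$ be closed. Suppose first that $\alpha=d\beta$ with $\beta\in\cC$. On a parabolic end $\beta$ is closed. After subtracting an exact form, we may assume that it is pulled back from $N$ there. Then $\beta\in\cW(M)$ by Lemma \ref{par}.

Conversely, suppose that $\alpha=d\beta$ with $\beta\in\cW(M)$. We may take $\beta$ smooth. On a non-parabolic end, write $\alpha=c\in C$ and $\beta=\beta_t+dt\wedge\gamma_t$. Then $d_N\beta_t=c$ and $\partial_t\beta_t=d_N\gamma_t$. So $I(\beta_t)$ does not depend on $t$. The fields $X_z$ have constant length, hence
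$$t^{\nu-1}|I(\beta_t)|^2\le\text{const}\cdot\|\beta_t\|_t^2 .$$
Since $\int^\infty t^{\nu-3}(\log t)^{-2}\,dt=\infty$ and $\beta\in\cW$, we get $I(\beta_t)=0$. Thus $c$ is exact in $\ker I$, and $c=0$ by Lemma \ref{link}. Now $\beta_t$ is a closed element of $\ker I$, so by the same lemma it is cohomologous to some $c'\in C$. Therefore $\beta=c'+d\gamma'$ on $E$, with $\gamma'$ smooth. Extending the forms $\gamma'$ to $M$, we obtain a primitive $\beta-d\gamma'$ of $\alpha$ in $\cC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If all the ends are parabolic, the two complexes of Theorem \ref{general} compute $H^*_c(M)$ and $H^*(M)$. If no end is parabolic, they coincide, and we have the exact sequence
\begin{equation}\label{ses}
0\longrightarrow\Omega(M_0,\ker I)\longrightarrow\Omega^*(M_0)\xrightarrow{\ I\ }\bigoplus_EH^*(\T)^G\longrightarrow0 .
\end{equation}
By Lemma \ref{link}, its long exact sequence is the one in the statement. When $G$ is trivial, comparison with the long exact sequence of $\iota$ shows that $\cH^k(M)$ and $H^k(M,\T)$ have the same dimension.
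\end{proof}

\subsection{An $L^2$ Chern--Gauss--Bonnet formula}

\begin{proof}[Proof of Theorem \ref{GB}]
We return to the original metric. By \eqref{ses} and the identity $\sum_k(-1)^k\operatorname{tr}\Lambda^k\gamma=\det(\mathrm{Id}-\gamma)$,
$$\chi_{L^2}(M)=\chi(M)-\sum_E\frac1{|G|}\sum_{\gamma\in G}\det(\mathrm{Id}-\gamma),$$
where the determinant is $1$ when $\nu=n$. At infinity $|\Omega^g|\le C\kappa(r)^{n/2}\le C'r^{2-n}\kappa(r)$, and $\vol B(o,R)=O(R^n)$. Since $\sum_i4^i\kappa(2^i)<\infty$, the Euler form is integrable.

Apply Chern's formula to the domain bounded by the hypersurfaces $N$ of Section 4, one in each end, and let $j\to\infty$. By \eqref{shape}, the boundary integrand is bounded at scale $R_j$. Using the flow of $\nabla h$, we can bound $\vol N$ by a constant times the volume of $E\cap\{1/2\le r\le2\}$, which is $O(R_j^{\nu-n})$ at this scale. So the boundary term tends to $0$ if $\nu<n$.

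If $\nu=n$, the shape operator tends to the identity, and the integrand tends to $1/\vol\Sp^{n-1}$. The map $\sigma:\tN\to\Sp^{n-1}$ is then an almost isometric diffeomorphism, so the boundary term tends to $1/|\pi_1(E)|$.
\end{proof}

\subsection{The decay condition is optimal}
The surfaces below are of the kind constructed by Abresch \cite{Ab}. We include the short argument.

\begin{pro}\label{sharp}
Let $\kappa$ be positive, continuous and nonincreasing, with $\int_0^\infty t\kappa(t)\,dt=\infty$. For every $n\ge2$ there is a complete manifold $M^n$ with $|\Rm|\le\kappa(r)$ and $\dim\cH^k(M)=\infty$ for all $0<k<n$.
\end{pro}

\begin{proof}
Choose a smooth function $b$, constant near $0$, with $\kappa(t+1)/4\le b(t)\le\kappa(t+1)/2$. Let $w''=bw$, $w(0)=0$, $w'(0)=1$. Then $w\ge t$, so $w'\to\infty$. The plane with metric $dt^2+w^2d\theta^2$ has curvature $-b(t)$. By Clairaut's relation, a complete geodesic at distance $a$ from the origin subtends the angle
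$$2\int_a^\infty\frac{w(a)\,dt}{w\sqrt{w^2-w(a)^2}}\le\frac\pi{w'(a)},$$
which tends to $0$ as $a\to\infty$.

We can therefore choose pairs of geodesics $\ell_i,\ell_i'$, both at distance $a_i\to\infty$ from the origin, lying in pairwise disjoint sectors in the order $\ell_1,\ell_2,\ell_1',\ell_2',\ell_3,\ell_4,\ell_3',\ell_4',\dots$. Remove the outer half-planes that they bound. Glue $\ell_i$ to $\ell_i'$ by the reflection that fixes the origin and exchanges them. The result is a complete orientable surface of infinite genus, on which the distance to the origin is still $t$. Its metric is $C^2$, being locally a double along a geodesic.

Approximation in the strong $C^2$ topology gives a smooth complete metric with curvature bounded by $\kappa(r+1/2)$. Let $M$ be the product of this surface with a flat $(n-2)$-torus of diameter at most $1/2$. Then $|\Rm|\le\kappa(r)$. For $0<k<n$, the space $\ima(H^k_c(M)\to H^k(M))$ has infinite dimension, and on any complete manifold it injects into $\cH^k(M)$ \cite{An}.
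\end{proof}

\end{document}
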